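# Regluing a symplectic cut along K3 surfaces and exotic symplectic Calabi-Yau structures on the quintic 3-fold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smooth manifold underlying the quintic 3-fold carries infinitely many symplectic forms with $c_1=0$, all in the hyperplane class, no two of which are deformation equivalent. Their Gromov-Witten numbers of lines take every integer value below a fixed bound. Infinitely many such forms exist also on every Calabi-Yau complete intersection 3-fold in a projective space. More generally, they exist on every simply connected spin 6-manifold with torsion-free homology and $b_2=1$ whose invariants lie in an explicit range. The forms come from symplectic sums along K3 surfaces. Changing the identification along one cut preserves the diffeomorphism type, while the degeneration formula shows that it changes the number of lines.

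MSC number 2020: 53D35; 53D45, 14J32, 14J28.

## 0. Introduction and outline.

Liu and Yau [L-Y] study Gromov-Witten theory under a symplectic cut, with compact Calabi-Yau 3-folds and their conifold transitions in view. Cuts, sums and conifold transitions ([S-T-Y]) are symplectic operations, and nothing forces their output to be Kähler. This raises a basic question: *do the topology of a Calabi-Yau 3-fold and the condition $c_1=0$ determine its symplectic structure, or at least its Gromov-Witten invariants, up to finitely many choices?*

We show that the answer is negative already for the quintic. Our tool is the gluing formula for a symplectic cut, in the case where the Lagrangian submanifold is empty.

Let $(X,\omega)$ be a closed symplectic 6-manifold with $c_1=0$ and $H_2(X)\simeq\mathbb Z$. Write $\mathrm{Lines}(X,\omega)$ for the genus-0 Gromov-Witten invariant of the generator with positive area. This number is preserved by diffeomorphisms and by deformations of $\omega$. For the Kähler quintic it is $2875$.

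**Theorem A [exotic quintics].** *There is an integer $N_0$ with the following property. For every integer $N\le N_0$, the smooth quintic 3-fold carries a symplectic form in the hyperplane class with $c_1=0$ and $\mathrm{Lines}=N$. In particular, it carries infinitely many pairwise deformation-inequivalent symplectic forms.*

**Theorem B [6-manifolds with $b_2=1$].** *Let $M$ be a closed, oriented, simply connected spin 6-manifold with torsion-free homology, $H^2(M)=\mathbb ZH$, and $b_3(M)\ge4$. Put $d=H^3$ and $c=-\frac12p_1(M)\cdot H$. Suppose that*
$$58\le c\le 4d+30,$$
*where $58$ may be replaced by $52$ if $24$ divides $2d+c$. Then $M$ carries infinitely many symplectic forms in the class $H$, with $c_1=0$ and with pairwise distinct numbers of lines.*

**Corollary C [Calabi-Yau 3-folds of Picard number one].** *The following carry infinitely many pairwise deformation-inequivalent symplectic forms with $c_1=0$:*

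1. *every smooth Calabi-Yau complete intersection 3-fold in a projective space;*
2. *every non-rigid simply connected projective Calabi-Yau 3-fold with torsion-free homology and $H^2=\mathbb ZH$, where $H$ is very ample and $c_2\cdot H\ge58$.*

In each family the forms are cohomologous, and their almost-complex structures are homotopic by [Wa: Theorem 9]. Only finitely many of them can be deformation equivalent to Kähler forms, because polarized manifolds with a fixed Hilbert polynomial form finitely many families ([Ma]).

Ruan [Ru] and Ruan-Tian [R-T] used Gromov-Witten invariants to distinguish symplectic forms on products of a 4-manifold with $S^2$. For pairs of diffeomorphic Calabi-Yau 3-folds of higher Picard number, see [Gr] and [Wi]; for a survey of the uniqueness problem, see [Sa]. Symplectic 6-manifolds with $c_1=0$ and new topology are constructed in [S-T-Y], [F-P1], [F-P2], and [Ak]. We know of no earlier example in the literature of an exotic symplectic form on the quintic, or of a 6-manifold with $b_2=1$ and infinitely many symplectic deformation classes.

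Several of our ingredients are known.

- Gluing two 3-folds along an anticanonical K3 surface goes back to [K-N], [Ty], and [Lee].
- A twist of the gluing is used by Kovalev [Ko] for $G_2$-manifolds, and by Hashimoto-Sano [H-S] for non-Kähler complex 3-folds with unbounded topology.
- Tolman [To] uses forms that tame a K3 structure as reduced spaces of circle actions.

The new points here are gluings that keep the topology fixed while changing the curve count, and two building blocks small enough to fit together in volume $5$. The argument runs as follows:

$$
\begin{array}{c}
\boxed{\text{two log Calabi-Yau ends and a broken line of symplectic classes on a K3 surface}}\\
\Downarrow\\
\boxed{\text{a symplectic sum with } c_1=0,\ b_2=1,\text{ and prescribed Wall invariants}}\\
\Downarrow\\
\boxed{\text{regluing of one cut by an isometry of the K3 lattice}}\\
\Downarrow\\
\boxed{\text{the same smooth manifold with a different number of lines}}
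\end{array}
$$

*Convention.* Standard facts on K3 surfaces can be found in [B-H-P-V: Chap. VIII] and [Hu].

- (Co)homology has integer coefficients unless otherwise noted. Poincaré dual classes are identified.
- $E$ is the negative definite $E_8$-lattice, and $E(2)$ is $E$ with its form doubled.
- $\Lambda=U^{\oplus3}\oplus E\oplus E$ is the K3 lattice. The $i$-th copy of $U$ has a basis $u_i,v_i$ with $u_i^2=v_i^2=0$ and $u_i\cdot v_i=1$.
- We fix an orientation of the positive 3-planes in $\Lambda_{\mathbb R}$. The isometries that preserve it form $O^+(\Lambda)$.
- The *normal class* of a symplectic divisor is the first Chern class of its normal bundle.

**Outline.**

1. Standard forms on K3 surfaces, walls, and necks.
2. Two kinds of ends.
3. Chains and their topology.
4. The number of lines under a regluing.
5. Exotic symplectic Calabi-Yau structures.

## 1. Standard forms on K3 surfaces, walls, and necks.

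### 1.1 Standard symplectic forms.

**Definition 1.1.1 [standard form, positive class].** A *marked K3* is a manifold $D$ diffeomorphic to a K3 surface, together with an isometry $H^2(D)\simeq\Lambda$.

A K3 complex structure $I$ on $D$, with holomorphic 2-form $\Omega$, is *admissible* if $\mathrm{Re}\,\Omega$, $\mathrm{Im}\,\Omega$, and a Kähler class give the fixed orientation. A symplectic form on $D$ is *standard* if it tames an admissible $I$.

For $a\in\Lambda_{\mathbb R}$, a class $C\in\Lambda$ is *$a$-positive* if it is primitive, $C^2\ge-2$, and $a\cdot C>0$.

The next lemma is known to experts, cf. [To].

**Lemma 1.1.2 [uniqueness].** *Two marked K3's with standard forms in the same class $a$ are symplectomorphic by a map that respects the markings.*

*Proof.* Let $\tau$ tame an admissible $I$, and write $[\tau]=a'+\mathrm{Re}(\lambda[\Omega])$ with $a'$ of type $(1,1)$. The form $\tau-\mathrm{Re}(\lambda\Omega)$ still tames $I$. So $a'$ has positive square and is positive on all curves and all Kähler classes. Hence it is a Kähler class.

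Let $\alpha$ be its Ricci-flat representative. Then $\alpha+\mathrm{Re}(\lambda\Omega)$ tames $I$, and it is isotopic to $\tau$ by Moser's theorem. It is a Kähler form for an admissible complex structure in the twistor sphere of $\alpha$. We may therefore assume that both given forms are Kähler.

By the Torelli theorem and the surjectivity of the refined period map ([B-H-P-V: VIII.12, VIII.14]), admissible marked K3 surfaces with Kähler class $a$ are parameterized by their periods. The periods fill one component of the space of oriented positive 2-planes in $a^\perp$, minus a locally finite union of complex hypersurfaces. This set is connected. A path in it gives a smooth family of Kähler forms in a constant class, and Moser's theorem applies again. $\square$

**Lemma 1.1.3 [symplectic curves].** *Let $a^2>0$, and let $C$ be zero or $a$-positive. There is a marked K3 with an admissible $I$, tamed by a symplectic form of class $a$, such that $\mathrm{Pic}(I)=\mathbb ZC$. If $C\ne0$, it is represented by a smooth connected $I$-holomorphic curve.*

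*Proof.* A positive 3-plane through $a$ contains a 2-plane $\Pi\subset C^\perp$ with $a\notin\Pi$. Perturb $\Pi$ inside $C^\perp$ so that $\Pi^\perp\cap\Lambda=\mathbb ZC$, keeping $\Pi+\mathbb Ra$ positive.

Let $a'$ be the component of $a$ in $\Pi^\perp$. Then $a'^2>0$ and $a'\cdot C=a\cdot C$, so no $(-2)$-class is orthogonal to both $\Pi$ and $a'$. Orient $\Pi$ suitably. There is then an admissible $I$ with period $\Pi$ and a Kähler form $\alpha$ in the class $a'$. The required form is $\alpha+\mathrm{Re}(\lambda\Omega)$ for a suitable $\lambda$.

If $C\ne0$, it is effective by Riemann-Roch. Every member of $|C|$ is reduced and irreducible, since $C$ generates the Picard group. For $C^2=-2$ the unique member is a smooth rational curve. For $C^2\ge0$ the system is base point free, and its general member is smooth. $\square$

No Hodge index inequality between $a$ and $C$ is required here. This is the freedom that the Kähler category lacks.

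**Lemma 1.1.4 [taming].** *Let $\alpha,\eta$ be 2-forms on a compact almost-complex manifold. Suppose that $\alpha(v,Jv)\ge0$ for all $v$, and that $\eta(v,Jv)>0$ whenever $v\neq 0$ and $\alpha(v,Jv)=0$. Then $\alpha+\delta\eta$ tames $J$ for all small $\delta>0$. The bound on $\delta$ is uniform in compact families.*

*Proof.* On the unit sphere bundle, $\eta(v,Jv)$ is positive near the zero set of $\alpha(v,Jv)$. Elsewhere $\alpha(v,Jv)$ is bounded below by a positive constant. $\square$

### 1.2 Walls and necks.

**Lemma/Definition 1.2.1 [wall, neck].** *Let $a^2>0$ and $\nu_-,\nu_+\in\Lambda$. Suppose that $C=\nu_--\nu_+$ is zero or $a$-positive. For every small $\delta>0$ there is a closed symplectic 6-manifold $(Z,\omega)$, with a map $p$ to a marked K3 and two disjoint sections $D_\pm$, such that:*

1. *$c_1(Z)=D_-+D_+$ and $[\omega]=p^*a+\delta(D_-+D_+)$.*
2. *$D_\pm$ has normal class $\pm\nu_\pm$, and $\omega|_{D_\pm}$ is standard, of class $a\pm\delta\nu_\pm$.*
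3. *$Z$ is simply connected with torsion-free homology. Via $p^*$, the group $H^2(Z)/\langle D_-,D_+\rangle$ is $\Lambda$ if $C\ne0$, and is $\Lambda/\mathbb Z\nu_+$ if $C=0$.*
4. *$\chi(Z)=48-C^2$, $\;c_2(Z)\cdot[\omega]=48\delta+a\cdot C$, and*
$$[\omega]^3=3\int_0^\delta\big((a-t\nu_-)^2+(a+t\nu_+)^2\big)\,dt .$$

We call $Z$ a *wall* if $C\neq0$ and a *neck* if $C=0$.

*Proof.* Take $(D,I)$ and a taming form $\tau$ from Lemma 1.1.3. Let $s$ be a holomorphic section of $\mathcal O(C)$ with smooth zero locus, also denoted $C$. Choose a smooth line bundle $\mathcal L_+$ with a unitary connection and $c_1=-\nu_+$. Put $\mathcal L_-=\mathcal O(C)\otimes\mathcal L_+^{-1}$, with the connection induced by a Chern connection on $\mathcal O(C)$.

The connections and $I$ define an almost-complex structure $J$ on the bundle of lines in $\mathcal L_+\oplus\mathcal L_-\oplus\mathbb C$. Its projection $p$ to $D$ is holomorphic. Set
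$$Z=\{[x_+:x_-:w]\;:\;x_+x_-=s\,w^2\},\qquad D_\pm=\{x_\mp=w=0\}.$$
Multiplication $\mathcal L_+\oplus\mathcal L_-\to\mathcal O(C)$ is holomorphic, and $s$ vanishes transversally. So $Z$ is a smooth almost-complex submanifold. A neighborhood of $D_\pm$ in $Z$ is the total space of $\mathcal L_\pm^{-1}$, with the almost-complex structure given by its connection.

Let $\eta$ be a curvature form of $\mathcal O(1)$ that is positive on the fibers, and let $\zeta=[\eta]$. On $Z$ we have $\zeta=D_-+D_+$. By Lemma 1.1.4, $\omega=p^*\tau+\delta\eta$ tames $J$ for small $\delta$. By adjunction,
$$c(Z)=p^*c(D)\,\frac{(1+\zeta)(1+\zeta-\nu_+)(1+\zeta+\nu_-)}{1+2\zeta+C}.$$
Thus $c_1(Z)=\zeta$ and $c_2(Z)=p^*c_2(D)+(\zeta-\nu_+)(\zeta+\nu_-)$. This gives (1) and (2), and also $c_2(Z)\cdot p^*a=a\cdot C$. Moreover $c_2(Z)\cdot D_\pm=24$.

Over $C$ the fibers are pairs of lines. Let $T_\pm$ be the surface swept out by the lines that meet $D_\pm$. Projection to $[x_+:w]$ exhibits $Z$ as the blow-up of a $\mathbb P^1$-bundle over $D$ along a copy of $C$, with exceptional divisor $T_-$. The zero set of $x_+$ gives the relation $T_-=D_+-D_--p^*\nu_+$. This proves (3) and the formula for $\chi$. The volume follows by expanding $[\omega]^3$. $\square$

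**Lemma 1.2.2 [filling a segment].** *Let $\nu\in\Lambda$, and suppose that $(a+t\nu)^2>0$ for $t$ in a compact interval. The interval can be subdivided so that each subinterval $[t-\delta,t+\delta]$ is realized by a neck with data $(a+t\nu,\nu,\nu,\delta)$.*

*Proof.* Fix $t_0$, and choose $(I,\tau)$ for the class $a+t_0\nu$. Let $\vartheta$ be a closed form in the class $\nu$. For $t$ near $t_0$, the form $\tau+(t-t_0)\vartheta$ tames $I$. The construction above then works with a bound on $\delta$ that is uniform in $t$. Compactness finishes the proof. $\square$

## 2. Two kinds of ends.

**Definition 2.0.1 [end].** An *end* consists of a closed simply connected symplectic 6-manifold $Y$ with torsion-free homology, a marked K3 $D\subset Y$, a class $H_Y\in H^2(Y)$, and a number $0<s<1$. Write $L=H_Y|_D$, and let $\nu$ be the normal class of $D$. We require:

- $c_1(Y)=D$;
- the symplectic form has class $H_Y-sD$ and is standard on $D$;
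- the restriction $H^2(Y)\to\Lambda$ is injective, with image denoted $N$;
- $\nu$ is primitive, and $(L-t\nu)^2>0$ for $0\le t\le s$.

### 2.1 The ends $P_\ell$: $\mathbb P^1$-bundles over a del Pezzo surface of degree one.

Let $S$ be a del Pezzo surface of degree $1$, and let $\kappa=c_1(S)$. Then $H^2(S)=\mathbb Z\kappa\oplus E$ and $\chi(S)=11$. There are finitely many irreducible rational curves $\Gamma$ with $\kappa\cdot\Gamma=1$. They are the singular members of $|\kappa|$ and the $240$ exceptional curves. The classes of the latter add up to $240\kappa$.

Choose a smooth $\Delta\in|2\kappa|$ that meets all these curves transversally at smooth points. Let $\pi:D\to S$ be the K3 double cover branched along $\Delta$, and let $\iota$ be its involution. The ramification curve has class $\pi^*\kappa$.

The $\iota$-invariant lattice has rank $9$ and discriminant $2^9$ ([Ni2: Theorem 4.2.2]). It therefore equals $\pi^*H^2(S)\simeq\langle2\rangle\oplus E(2)$, which is thus primitive.

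**Proposition 2.1.1 [the end $P_\ell$].** *Let $k,L\in\Lambda$ satisfy*
$$k^2=2,\qquad k\cdot L=3,\qquad L^2=2\ell>0 .$$
*Let $G\simeq E(2)$ be a sublattice orthogonal to $k$ and $L$, and suppose that $\mathbb Zk+\mathbb ZL+G$ is primitive. Then there is an end $P_\ell$ with this $L$, and with*
$$N=\mathbb Zk+\mathbb ZL+G,\quad \nu=2L-k,\quad H_Y^3=\ell+1,\quad c_2\cdot H_Y=13,\quad \chi=22 .$$
*Its K3 is the double cover $D$, marked so that $\pi^*\kappa=k$ and $\pi^*E=G$.*

*Proof.* A primitive embedding of $\langle2\rangle\oplus E(2)$ in $\Lambda$ is unique up to isometry ([Ni1: Theorem 1.14.4]). One such embedding is orthogonal to a copy of $U$, and $-1$ on that copy reverses the orientation of positive 3-planes. So there is a marking as stated for which the complex structure of $D$ is admissible.

**The bundle.** Let $\mathcal L$ be a smooth line bundle on $D$ with $c_1=L$. We construct a smooth version $V$ of the direct image $\pi_*\mathcal L$.

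Let $\mathcal T$ be a tubular neighborhood of $\Delta$. The map $\pi^{-1}\mathcal T\to\mathcal T$ is a homotopy equivalence. So over $\pi^{-1}\mathcal T$ we may identify $\mathcal L$ with $\pi^*\mathcal M$ for a line bundle $\mathcal M$ on $\mathcal T$. After shrinking $\mathcal T$, choose a unitary connection on $\mathcal L$ that is pulled back from $\mathcal M$ there. Let $z$ be the anti-invariant holomorphic section of $\pi^*K_S^{-1}$ that vanishes on the ramification curve. Define
$$V_x=\bigoplus_{y\in\pi^{-1}(x)}\mathcal L_y\quad(x\notin\Delta),\qquad V|_{\mathcal T}=\mathcal M\otimes(\mathcal O\oplus K_S),$$
and glue by $(\alpha,\beta)\mapsto(\alpha+\beta z(y))_y$.

Let $p:P_\ell\to S$ be the bundle of rank-one quotients of $V$, and put $H_Y=\xi=c_1(\mathcal O(1))$. The evaluation map $\pi^*V\to\mathcal L$ embeds $D$ in $P_\ell$ as a bisection, with $\xi|_D=L$.

**The symplectic form.** Over $S-\Delta$, the connection defines an almost-complex structure on $P_\ell$. Over $\mathcal T$, use the complex structure of $\mathbb P(\mathcal O\oplus K_S)$. The two agree on the overlap, because $\mathcal M$ disappears on projectivizing and the gluing matrix is holomorphic. For the resulting $J$, both $p$ and the embedding of $D$ are holomorphic.

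Let $\omega_S$ be a Kähler form in the class $\kappa$, and let $\eta$ be a fiberwise positive closed form in the class $\xi$. By Lemma 1.1.4,
$$s\,p^*\omega_S+(1-2s)\eta$$
tames $J$ for $s$ slightly less than $\frac12$. In particular, it is standard on $D$.

**The invariants.** We have $c_1(P_\ell)=2\xi-p^*c_1(V)+p^*\kappa$. The class $c_1(P_\ell)-D$ has degree $0$ on the fibers, so it is pulled back from $S$. It restricts to $c_1(D)=0$ on $D$, so it vanishes.

Now $3\kappa=\pi_*L=p_*(\xi\cdot D)=c_1(V)+\kappa$. Hence
$$c_1(V)=2\kappa,\qquad D=2\xi-p^*\kappa,$$
and the symplectic class is $\xi-sD$. From $2\ell=\xi^2\cdot D=2\xi^3-2$ we get $\xi^3=\ell+1$. From $c_2=p^*c_2(S)+p^*\kappa\,(2\xi-2p^*\kappa)$ we get $c_2\cdot\xi=11+4-2=13$.

The restriction to $D$ is injective because $L\neq\frac32k$. Finally, $L-t\nu=(1-2t)L+tk$ has positive square for $0\le t\le\frac12$. $\square$

### 2.2 The end $W$: a fibration in del Pezzo surfaces of degree one.

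**Proposition 2.2.1 [the end $W$].** *Let $L,f\in\Lambda$ satisfy $L^2=2$, $L\cdot f=1$, and $f^2=0$. Then there is an end $W$ with this $L$, and with*
$$N=\mathbb ZL+\mathbb Zf,\quad \nu=L-f,\quad H_Y^3=3,\quad c_2\cdot H_Y=35,\quad\chi=-158 .$$

*Proof.* Consider the toric $\mathbb P(1,1,2,3)$-bundle over $\mathbb P^1$ whose homogeneous coordinates have the following divisor classes.

| $t_0,\ t_1$ | $u$ | $w$ | $x$ | $y$ |
|---|---|---|---|---|
| $F$ | $H-2F$ | $H-F$ | $2H$ | $3H$ |

The system $|6H|$ is base point free. Its general member $W$ misses the two singular curves of the ambient space, because its equation involves $x^3$ and $y^2$. So $W$ is smooth.

The divisor $D=W\cap\{w=0\}$ is a general Weierstrass K3 surface
$$y^2=x^3+a_8(t)xu^4+b_{12}(t)u^6 .$$
It has fiber class $f=F|_D$ and section $\sigma=\{u=w=0\}$. Put $H_Y=H$, so that $H|_D=\sigma+2f$. The group $O^+(\Lambda)$ is transitive on the embeddings of $U$. So we can mark $D$ admissibly with $H|_D$ and $F|_D$ equal to the given $L$ and $f$.

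The classes $H$ and $F$ are nef and span the Picard group of the ambient space over $\mathbb Q$. Hence $H-\frac12D=\frac12(H+F)$ is a Kähler class, and we take $s=\frac12$. The class $L-t\nu=(1-t)L+tf$ has positive square for $0\le t\le\frac12$.

On $W$ we have $F^2=0$ and $H^2F=1$. Also $(H-2F)(H-F)H=H\cdot\sigma=0$, so $H^3=3$. Adjunction gives
$$
\begin{aligned}
c(W)&=\frac{(1+F)^2(1+H-2F)(1+H-F)(1+2H)(1+3H)}{1+6H}\\
&=1+(H-F)+(11H^2+2HF)-(49H^3+11H^2F).
\end{aligned}
$$
Thus $c_1=D$, $c_2\cdot H=35$, and $\chi=-158$.

It remains to find the topology of $W$. The open set $\{(u,w)\ne0\}$ of the ambient space is a rank-2 vector bundle over the Hirzebruch surface $\mathbb F_1$. Since $H$ is very ample on $\mathbb F_1$, the system $|6H|$ embeds this smooth 4-fold in a projective space, and $W-\sigma$ is a general hyperplane section.

By the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties ([G-M: Part II, Sec. 1.2]), the map $W-\sigma\to\mathbb F_1$ is an isomorphism on $\pi_1$ and $\pi_2$. The curve $\sigma$ has real codimension $4$. So $W$ is simply connected and $H_2(W)\simeq\mathbb Z^2$, with dual basis $H,F$. By Poincaré duality, its homology is torsion-free. $\square$

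## 3. Chains and their topology.

Let $Y_1,Y_2$ be ends, with data $H_i,N_i,L_i,\nu_i,s_i$.

**Definition 3.1 [matching ends].** Suppose that $N_1+N_2$ is primitive in $\Lambda$.

- The ends *match with one wall* if $L_1=L_2=:L$, $\;N_1\cap N_2=\mathbb ZL$, and $C:=\nu_1+\nu_2$ is $L$-positive.
- They *match with two walls* if $N_1\cap N_2=0$, the class $\nu:=L_2-L_1$ is primitive, every class on the segment $[L_1,L_2]$ has positive square, $C_1:=\nu_1-\nu$ is $L_1$-positive, and $C_2:=\nu_2+\nu$ is $L_2$-positive.

**The chain of a matching pair.** Consider the broken line in $\Lambda_{\mathbb R}$ with successive vertices
$$L_1-s_1\nu_1,\qquad L_1,\qquad L_2,\qquad L_2-s_2\nu_2 .$$
Traverse its segments with velocities $\nu_1$, $\nu$, $-\nu_2$. This takes times $s_1$, $1$, $s_2$. The middle segment is absent in the case of one wall.

Place a wall at each corner, with $\nu_-$ and $\nu_+$ the incoming and outgoing velocities. Fill the rest of the broken line with necks by Lemma 1.2.2. Put $Y_1$ at the bottom and $Y_2$ at the top.

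Adjacent pieces contain marked K3's with standard forms in the same class and with opposite normal classes. Identify these by Lemma 1.1.2, and form the symplectic sum ([Go]). We call the result $(X,\omega)$ a *chain*. The union of the K3's of a piece $Y$ is denoted $\partial Y$, so that $c_1(Y)=\partial Y$.

**Proposition 3.2 [topology of a chain].** *A chain is simply connected, has torsion-free homology, and has $c_1=0$. The class $H=[\omega]$ generates $H^2(X)\simeq\mathbb Z$. With one wall,*
$$
\begin{aligned}
H^3&=H_1^3+H_2^3,\\
c_2\cdot H&=c_2\cdot H_1+c_2\cdot H_2+L\cdot C,\\
\chi&=\chi(Y_1)+\chi(Y_2)-48-C^2 .
\end{aligned}
$$
*With two walls,*
$$
\begin{aligned}
H^3&=H_1^3+H_2^3+L_1^2+L_1\cdot L_2+L_2^2,\\
c_2\cdot H&=c_2\cdot H_1+c_2\cdot H_2+24+L_1\cdot C_1+L_2\cdot C_2,\\
\chi&=\chi(Y_1)+\chi(Y_2)-48-C_1^2-C_2^2 .
\end{aligned}
$$

*Proof.* For a piece $Y$, let $Y^\circ$ be the complement of an open tubular neighborhood of $\partial Y$. Then $X$ is the union of the $Y^\circ$, glued along circle bundles $\Sigma$ over K3's.

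The Euler class $e$ of each $\Sigma$ is primitive. So $\Sigma$ is simply connected and $H^2(\Sigma)=\Lambda/\mathbb Ze$. The group $\pi_1(Y^\circ)$ is normally generated by meridians, and these are trivial in $\Sigma$. Hence $X$ is simply connected.

The exact sequence of $(Y,Y^\circ)$ shows that $H^3(Y^\circ)$ is torsion-free. It also shows that $H^2(Y^\circ)$ is $H^2(Y)$ modulo the components of $\partial Y$. The Mayer-Vietoris sequence reads
$$0\to H^2(X)\to\bigoplus H^2(Y^\circ)\xrightarrow{\ r\ }\bigoplus H^2(\Sigma)\to H^3(X)\to\bigoplus H^3(Y^\circ).$$

By Lemma 1.2.1 (3), the necks do not affect the kernel or the cokernel of $r$.

- With one wall, $r$ reduces to the natural map $N_1/\mathbb Z\nu_1\oplus\Lambda\oplus N_2/\mathbb Z\nu_2\to\Lambda/\mathbb Z\nu_1\oplus\Lambda/\mathbb Z\nu_2$. Its kernel is $N_1\cap N_2=\mathbb ZL$.
- With two walls, the kernel is $\{(a_1,a_2)\in N_1\times N_2:\ a_2-a_1\in\mathbb Z\nu\}=\mathbb Z(L_1,L_2)$.

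In both cases the cokernel is $\Lambda/(N_1+N_2)$, which is free. So $H^3(X)$ is torsion-free, and by duality so is all the homology.

On a wall, $[\omega]$ restricts to the class at the corresponding corner. Hence $[\omega]$ is the generator just found. The class $c_1(X)$ vanishes on every $Y^\circ$, so it is zero.

The sum $X$ is oriented cobordant to the disjoint union of the pieces, by a cobordism over which the symplectic class extends ([Go: Sec. 1]). So $[\omega]^3$ and $p_1\cdot[\omega]$ are additive over the pieces. The numbers $c_1(Y)^2\cdot[\omega]$ add up to zero, because the normal classes cancel in pairs. Therefore $c_2\cdot[\omega]$ is additive too.

For an end,
$$(H_Y-sD)^3=H_Y^3-3\int_0^s(L-t\nu)^2dt,\qquad c_2\cdot(H_Y-sD)=c_2\cdot H_Y-24s .$$
Together with Lemma 1.2.1 (4), this gives $H^3$ and $c_2\cdot H$. Finally, each sum along a K3 lowers the total Euler characteristic by $48$. $\square$

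**Definition 3.3 [regluing].** Let $X$ be a chain. Let $g\in O^+(\Lambda)$ fix $L$ and $\nu_1$ in the case of one wall, and fix $L_1$ and $L_2$ in the case of two walls. Suppose that $N_1+gN_2$ is primitive, of the same rank as $N_1+N_2$.

Compose with $g$ the markings of the uppermost wall and of all pieces above it. At the cut just below that wall, $g$ fixes both the symplectic class and the normal class. So the same pieces can be summed again. The result is the *regluing* $X_g$.

The manifold $X_g$ is again a chain, with $C$ or $C_2$ replaced by its image under $g$. By Proposition 3.2, it has the same $H^3$, $c_2\cdot H$, and $\chi$ as $X$.

## 4. The number of lines under a regluing.

### 4.1 The degeneration formula.

Let $Y$ be a piece of a chain. Consider connected genus-0 relative stable maps to $(Y,\partial Y)$ of class $\beta$, with $r$ ordered contact points of prescribed orders. Since $c_1(Y)=\partial Y$, their moduli space has real virtual dimension $2r$. Evaluation at the contact points gives the relative invariant
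$$I\in H_{2r}(D^r;\mathbb Q).$$

We use the following formula as a black box. See [L-R: Sec. 5], [I-P2], and [L-Y: Corollaries 7.1.15 and 7.1.16]. It is the connected genus-0 part of the statement in [T-Z: Theorem 1.1]; that paper also contains a critical review of the analytic foundations.

**Theorem 4.1.1 [degeneration formula].** *For a chain $X$,*
$$\mathrm{Lines}(X)=\sum_\tau\frac{\prod_e m_e}{|\mathrm{Aut}\,\tau|}\,\Big\langle\bigotimes_v I_v\Big\rangle .$$
*The sum is over trees $\tau$ of total area $1$. Each vertex $v$ carries a piece and a class $\beta_v$ in it. Each edge $e$ joins vertices in adjacent pieces and carries a contact order $m_e\ge1$. The class $I_v$ is the relative invariant with the contact orders of the edges at $v$. The bracket contracts along the edges by the intersection pairing of the K3.*

We compute with the tame almost-complex structures constructed above. Near each point of $\partial Y$, they are either integrable or given by a line bundle with connection. So they satisfy the normal Nijenhuis condition of [I-P1].

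We use two standard properties of relative invariants. First, $I$ is carried by the image of the evaluation map. Second, regular curves contribute with their usual signs. Every regular curve below is a sphere whose normal operator is an extension of operators on line bundles of degree $\ge-1$. Such an operator is surjective and is homotopic through surjective operators to a complex linear one. So the signs are positive.

**Lemma 4.1.2 [invariants of walls and necks].** *Every nonzero invariant of a wall or a neck is of one of three types.*

1. *A **tube** has $p_*\beta=0$ and one contact point on each of $D_\pm$, of the same order $m$. Its invariant is a multiple of the diagonal, and equals the diagonal if $m=1$.*
2. *A **cap** lies in a wall, and has $p_*\beta=0$ and one contact point, of order $m$. Its invariant is a multiple of $C$, and equals $C$ if $m=1$.*
3. *A **horizontal** vertex lies in a wall, and $p_*\beta$ is a positive multiple of $C$.*

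*Proof.* The projection $p$ is holomorphic, and $\mathrm{Pic}(I)=\mathbb ZC$. So either we are in case (3), or the curve lies over a single point of $D$.

In the latter case the evaluation map lands in the small diagonal, which has real dimension $4$. Hence $r\le2$. If the total contact orders along $D_+$ and $D_-$ differ, the point must lie on $C$. Then $r=1$, and we have a cap. Otherwise we have a tube.

For $m=1$, the only tube over a point outside $C$ is the fiber, which has trivial normal bundle. The caps with $m=1$ are the lines of $T_+$ or $T_-$, which have normal bundle $\mathcal O\oplus\mathcal O(-1)$. These curves are regular, so both multiples are $1$. $\square$

### 4.2 Trees of area one.

Call an invariant of an end a *line invariant* if $H_Y\cdot\beta=1$.

**Lemma 4.2.1 [contributing trees].** *A tree that contributes to $\mathrm{Lines}(X)$ is of one of the following types.*

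- (a) *A vertex in an end carries a line invariant. Each of its edges continues through tubes to a cap in the nearest wall.*
- (b) *The tree is a single horizontal vertex.*
- (c) *There are two walls. A cap in one is joined to a cap in the other by tubes, and all contact orders are $1$.*

*Proof.* Necks contain only tubes. So the sum of the contact orders is the same at all cuts on one segment of the broken line. Let $n$ be this sum on the middle segment, and put $n=0$ if there is one wall. Adding the areas of the vertices gives
$$1=\sum_{v\text{ in an end}}H_Y\cdot\beta_v\;+\sum_{v\text{ horizontal}}L_v\cdot p_*\beta_v\;+\;n,$$
where $L_v$ is the class at the corner of the wall containing $v$.

For a vertex in an end, $H_Y\cdot\beta_v>s\,D\cdot\beta_v\ge0$. For a horizontal vertex, $L_v\cdot p_*\beta_v>0$. All terms are integers. So exactly one term equals $1$, and every vertex not accounted for by that term is a tube or a cap.

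A sequence of tubes runs monotonically along the chain. It can stop only in a wall or in an end. This leaves the three stated possibilities. $\square$

**Lemma 4.2.2 [line invariants of $P_\ell$].** *The only line invariant of $P_\ell$ with more than one contact point has contact orders $(1,1)$, and it equals the class of the graph of $\iota$. For each $m$, the sum of the line invariants with a single contact point of order $m$ is a rational multiple of $k$.*

*Proof.* If $\xi\cdot\beta=1$, then $D\cdot\beta=2-\kappa\cdot p_*\beta$. Since $p$ is holomorphic, a class with contact points has either $p_*\beta=0$ or $\kappa\cdot p_*\beta=1$.

Suppose first that $p_*\beta=0$. Then $\beta$ is the fiber class. Over a point outside $\Delta$, the only curve is the fiber itself. It is regular, and it meets $D$ transversally at two points exchanged by $\iota$. So the invariant with orders $(1,1)$ is the graph of $\iota$. A contact point of order $2$ must lie on the ramification curve, so that invariant is a multiple of $k$.

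Suppose next that $\kappa\cdot p_*\beta=1$. There is one contact point, of order $1$, and the curve projects onto one of the rational curves $\Gamma$ of Sec. 2.1. The contact point lies on $\pi^{-1}(\Gamma)$, which is irreducible by the choice of $\Delta$. So the members of $|\kappa|$ contribute a multiple of $k$.

Let $\Gamma$ be an exceptional curve. Then $\pi^{-1}(\Gamma)\simeq\mathbb P^1$, and $\mathcal L$ restricts to a holomorphic line bundle of degree $3$ on it. Its direct image is $V|_\Gamma\simeq\mathcal O(1)^{\oplus2}$. The curves over $\Gamma$ with $\xi\cdot\beta=1$ are therefore the horizontal rulings of $p^{-1}(\Gamma)\simeq\mathbb P^1\times\mathbb P^1$.

These rulings have normal bundle $\mathcal O\oplus\mathcal O(-1)$, and exactly one passes through each point of $\pi^{-1}(\Gamma)$. So the invariant is $\pi^*\Gamma$. The sum over the exceptional curves is $240k$. $\square$

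**Proposition 4.2.3 [lines under a regluing].** *Let $X$ be a chain.*

1. *If $X$ has two walls, then $\mathrm{Lines}(X_g)-C_1\cdot gC_2$ is independent of $g$.*
2. *If $X$ has one wall and $Y_1=P_\ell$, then $\mathrm{Lines}(X_g)-\frac12(\pi_*\,gC)^2$ is independent of $g$.*

*Proof.* The pieces of $X_g$ do not depend on $g$. So the contribution of a tree can depend on $g$ only if one of its edges crosses the reglued cut.

With two walls, the only such tree is that of type (c). By Lemma 4.1.2 it contributes $C_1\cdot gC_2$.

With one wall, such trees are of type (a), with their vertex in $P_\ell$. Each edge at this vertex is contracted with a multiple of $gC$, and the multiple does not depend on $g$.

By Lemma 4.2.2, the trees with one edge at this vertex contribute in total a constant multiple of $k\cdot gC$. Since $g$ fixes $k=2L-\nu_1$, this is independent of $g$.

The tree with two edges at this vertex has two automorphisms. It contributes
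$$\tfrac12\,gC\cdot\iota^*gC=\tfrac12\big((\pi_*\,gC)^2-C^2\big),$$
where we used $1+\iota^*=\pi^*\pi_*$. $\square$

## 5. Exotic symplectic Calabi-Yau structures.

We identify chains with the help of Wall's classification.

**Theorem 5.0.1 [Wall].** ([Wa: Theorem 5].) *A closed, oriented, simply connected spin 6-manifold with torsion-free homology and $H^2=\mathbb ZH$ is determined by $H^3$, $p_1\cdot H$, and $b_3$, up to an orientation-preserving diffeomorphism that preserves $H$. Moreover, $4H^3\equiv p_1\cdot H\pmod{24}$.*

For a chain we have $p_1=-2c_2$ and $b_3=4-\chi$.

Our regluings are Eichler transvections. For $b\in E\oplus E$, put
$$g_b(x)=x+(x\cdot v_3)\,b-(x\cdot b)\,v_3-\tfrac12b^2\,(x\cdot v_3)\,v_3 .$$
This is an isometry of $\Lambda$, and $g_bg_{b'}=g_{b+b'}$. It lies in $O^+(\Lambda)$, because the real isometries $g_{tb}$ join it to the identity.

### 5.1 The quintic.

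*Proof of Theorem A.* Put
$$L=u_1+v_1,\qquad k=u_2+v_2+3v_1,\qquad f=u_3+v_1+10v_2,\qquad G=\{(x,x):x\in E\}.$$
Then
$$L^2=k^2=2,\qquad k\cdot L=3,\qquad f^2=0,\qquad f\cdot L=1,\qquad f\cdot k=10 .$$
For $w\in E$, let $g=g_{(w,0)}$. It fixes $L$ and $k$, and
$$gf=f+(w,0)-\tfrac12w^2\,v_3 .$$

Project $\Lambda$ to the coefficients of $u_1,u_2,u_3$ and to the second copy of $E$. This maps $\mathbb ZL+\mathbb Zk+\mathbb Z\,gf+G$ isomorphically onto $\mathbb Z^3\oplus E$. So this sublattice is primitive of rank $11$ for every $w$.

Take $Y_1=P_1$ for the data $(k,L,G)$, and $Y_2=W$ for the data $(L,f)$. Then $N_1\cap N_2=\mathbb ZL$. The class
$$C=(2L-k)+(L-f)=3L-k-f$$
is primitive, with
$$L\cdot C=2,\qquad C^2=18+2-18-6+20=16 .$$
So the ends match with one wall. By Proposition 3.2, the chain $X$ and all its regluings $X_g$ have
$$H^3=2+3=5,\qquad c_2\cdot H=13+35+2=50,\qquad\chi=22-158-48-16=-200 .$$
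These are the invariants of the quintic. By Theorem 5.0.1, each $X_g$ is diffeomorphic to the quintic by a map that takes $[\omega]$ to the hyperplane class.

We have $gC\cdot k=-3$, and $gC\cdot(x,x)=-w\cdot x$ for $x\in E$. Identify $\kappa^\perp\subset H^2(S)$ with $E$ by $\pi^*x=(x,x)$. Then $\pi_*\,gC=-3\kappa-w$, which has square $9+w^2$. Proposition 4.2.3 (2) gives
$$\mathrm{Lines}(X_g)=N_0+\tfrac12w^2,\qquad N_0:=\mathrm{Lines}(X).$$
The number $N_0$ is an integer, being the invariant of a class of minimal area. The $E_8$-lattice represents every non-negative even integer, so $\frac12w^2$ takes every integer value $\le0$. $\square$

*Remark 5.1.1 [where the Kähler category is left].* We have $L^2\,C^2=32>4=(L\cdot C)^2$. By the Hodge index theorem, no complex structure on the K3 makes both $L$ and $C$ of type $(1,1)$.

*Remark 5.1.2 [what is not determined].* We have not computed $N_0$. In particular, we do not decide whether the value $2875$ occurs in this family.

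### 5.2 Six-manifolds with $b_2=1$.

*Proof of Theorem B.*

**The numerical data.** By Wall's congruence, $h=(2d+c)/12$ is an integer. The hypotheses give $d\ge6$, and hence $h\ge6$. Put
$$m=h-4,\qquad\ell_1=\lfloor m/2\rfloor,\qquad\ell_2=\lceil m/2\rceil,\qquad n=d-3m-2 .$$
Then $\ell_i\ge1$ and $c=44+6m-2n$.

We shall choose ends $Y_i=P_{\ell_i}$, with data $(k_i,L_i,G_i)$, such that
$$L_1\cdot L_2=n,\qquad k_1\cdot L_2=x,\qquad k_2\cdot L_1=y$$
for suitable integers $x,y$. We first check the numerical conditions of Definition 3.1. The two wall classes are
$$C_1=3L_1-k_1-L_2,\qquad C_2=3L_2-k_2-L_1 .$$

- We have $L_i\cdot C_i=6\ell_i-3-n$. The smaller of these numbers is $\frac c2-25$ if $h$ is even and $\frac c2-28$ if $h$ is odd. It is positive by hypothesis.
- The inequality $c\le4d+30$ is equivalent to $n\ge1-m$. Since $4\ell_1\ell_2\ge m^2-1>(m-1)^2$, we get $n>-\sqrt{L_1^2L_2^2}$. So every class on $[L_1,L_2]$ has positive square.
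- We have $C_1^2=2x+18\ell_1+2\ell_2-16-6n$, and there is a symmetric formula for $C_2^2$. Choose $x$ and $y$ so that $C_1^2=-2$ and $C_2^2=b_3(M)-6$.

**The lattice data.** Let $\theta$ be a Coxeter element of $E$. Its characteristic polynomial is the 30th cyclotomic polynomial, so $1-\theta$ and $1+\theta$ are invertible over $\mathbb Z$. Put
$$G_1=\{(w,w):w\in E\},\qquad G_2=\{(w,\theta w):w\in E\}.$$
Both are isometric to $E(2)$, and $G_1\oplus G_2=E\oplus E$ as groups.

For $b\in E$, write $\hat b=(b,-\theta b)$. This vector is orthogonal to $G_2$. Fix a root $\rho\in E$, and choose $b_0\in E$ with $\rho\cdot(1+\theta)b_0=y-4$. Define
$$
\begin{aligned}
L_1&=u_1+(\ell_1+2)v_1+(\rho,-\rho), &\qquad k_1&=u_3+v_3+3v_1+xv_2,\\
L_2&=u_2+\ell_2v_2+nv_1, & k_2(b)&=u_3+(1-b^2)v_3+4v_1+3v_2+\hat b,
\end{aligned}
$$
and let $k_2=k_2(b_0)$. Direct computation gives $L_i^2=2\ell_i$, $k_i^2=2$, $k_i\cdot L_i=3$, and the three prescribed products $n,x,y$. Both $k_i$ and $L_i$ are orthogonal to $G_i$.

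For any $b$, consider the vectors $L_1,\ L_2,\ k_1,\ k_2(b)-k_1$. Their coefficients on $u_1,u_2,u_3,v_1$ form a unitriangular matrix. So these vectors and $G_1\oplus G_2$ span a primitive sublattice of rank $20$. It follows that the ends $P_{\ell_1}$ and $P_{\ell_2}$ exist, that $N_1\cap N_2=0$, and that $\nu$, $C_1$, $C_2$ are primitive.

The ends therefore match with two walls. By Proposition 3.2, the chain $X$ has
$$
\begin{aligned}
H^3&=3m+2+n=d,\\
c_2\cdot H&=50+(6m-6-2n)=c,\\
\chi&=-4-C_1^2-C_2^2=4-b_3(M).
\end{aligned}
$$
So $X$ and its regluings are diffeomorphic to $M$ by Theorem 5.0.1.

**The regluings.** The vectors $b\in E$ with $\rho\cdot(1+\theta)b=0$ form a lattice of rank $7$. For such $b$, the isometry $g=g_{\hat b}$ fixes $L_1$, $L_2$, and $G_2$ pointwise, and it takes $k_2$ to $k_2(b_0+b)$. So the regluing $X_g$ is defined.

In $C_1\cdot gC_2$, the only term that depends on $b$ is
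$$k_1\cdot k_2(b_0+b)=2-(b_0+b)^2 .$$
This is unbounded, since $E$ is definite. By Proposition 4.2.3 (1), so is $\mathrm{Lines}(X_g)$. $\square$

*Proof of Corollary C.* (1) The quintic is covered by Theorem A. The other four families are simply connected, with torsion-free homology and $b_2=1$. They have the following invariants, which satisfy the hypotheses of Theorem B.

| multidegree | $(2,4)$ | $(3,3)$ | $(2,2,3)$ | $(2,2,2,2)$ |
|---|---|---|---|---|
| $d$ | 8 | 9 | 12 | 16 |
| $c$ | 56 | 54 | 60 | 64 |
| $b_3$ | 180 | 148 | 148 | 132 |

(2) Non-rigidity means $b_3\ge4$. By Riemann-Roch and Kodaira vanishing, $h=(2d+c)/12$ equals $h^0(H)$, which is at least $5$.

A smooth member of $|H|$ is a canonically embedded surface with $K^2=d$ and $p_g=h-1$. Castelnuovo's inequality $K^2\ge3p_g-7$ gives $d\ge3h-10\ge2h-5$. The inequality $d\ge 2h-5$ is equivalent to $c\le4d+30$. So Theorem B applies. $\square$
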